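# Two-dimensional character varieties and Fricke cubic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boalch and Paluba showed that one family of $G_2$ character varieties consists of Fricke cubic surfaces. We prove a theorem of this kind for every reductive group, every punctured surface and all conjugacy classes. If a Dehn twist has infinite order on a two-dimensional component of a character variety, then the normalization of that component is a Fricke cubic or $(\mathbb C^*)^2$. As an application we obtain Fricke cubics from Zariski dense representations into $F_4$, $E_6$ and $E_7$.

## 1. Introduction

Let $\Sigma$ be a closed connected oriented surface with $n\ge1$ points removed. Let $G$ be a connected complex reductive group, and let $\mathbf C=(\mathcal C_1,\dots,\mathcal C_n)$ be conjugacy classes in $G$. Put
$$R=\mathrm{Hom}(\pi_1\Sigma,G),\qquad M=R/\!/G .$$
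The *character variety* $M(\mathbf C)\subset M$ is the closed subvariety given by the representations whose monodromy at the $i$-th puncture lies in $\overline{\mathcal C_i}$. For semisimple classes it is the space $\mathcal M_B(\Sigma,G,\mathbf C)$ of [BP]. Closed surfaces are the case $n=1$, $\mathcal C_1=\{1\}$.

A *Fricke cubic* is an affine surface, possibly singular, of the form
$$xyz+x^2+y^2+z^2+b_1x+b_2y+b_3z+c=0. \tag{1}$$
These are the $\mathrm{SL}_2$ character varieties of the four-punctured sphere. Their standard Poisson bracket is $\{x,y\}=xy+2z+b_3$, and cyclically. Let $\iota_y$ and $\iota_z$ be the involutions exchanging the two roots of (1) in $y$ and in $z$. Then $\iota_y\iota_z$ is the action of a Dehn twist.

### Previous results

For $\mathrm{GL}_N$, further realizations of Fricke cubics come from the Fourier–Laplace transform [Bo1] and from middle convolution [Ka, CS, Ya]. For exceptional groups, the only result of this kind that I know is the theorem of Boalch and Paluba [BP]. They take $G=G_2$, three copies of the six-dimensional semisimple class and one regular semisimple class. By computing invariants they show that each component is a symmetric Fricke cubic.

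Boalch [Bo2] then stated the expectation that "any tame character variety of complex dimension two on the four-punctured sphere should be a Fricke-Klein-Vogt surface".

Two recent general results are related.

* Su [Su] constructs log Calabi–Yau compactifications of normalized character varieties for all $G$, under a genericity condition on $\mathbf C$. This does not determine which surfaces occur.
* Abboud [Ab] proves that a smooth affine surface is a torus or a Fricke cubic if it has a non-elementary automorphism group and can be completed by a cycle of rational curves.

Neither result is used below.

### New results

Let $X_0$ be a two-dimensional irreducible component of $M(\mathbf C)$, and let $X$ be its normalization. Call a simple closed curve $\gamma\subset\Sigma$ *active* if some regular class function of $\rho(\gamma)$ is nonconstant on $X_0$. Proposition 3 shows that $\gamma$ is active exactly when its Dehn twist $\tau_\gamma$ has infinite order on $X_0$, meaning that no nonzero power fixes $X_0$ pointwise.

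**Theorem A.** *Suppose that some curve $\gamma$ is active.*

1. *$X$ is isomorphic to a Fricke cubic or to $(\mathbb C^*)^2$.*
2. *The isomorphism takes the Goldman bracket to a nonzero constant multiple of the standard bracket. On the torus the standard bracket is $\{u_1,u_2\}=u_1u_2$.*
3. *In the Fricke case, the isomorphism can be chosen so that every regular class function of $\rho(\gamma)$ is a polynomial in $x$, and a nonzero power of $\tau_\gamma$ equals a nonzero power of $\iota_y\iota_z$.*

No genericity, semisimplicity, irreducibility or smoothness is assumed. The torus does occur, for $G=\mathbb C^*$ in genus one. Corollary 6 gives a test, at a single representation, that verifies the hypothesis and excludes the torus. We use it to prove the following.

**Theorem B.** *Let $\Sigma$ be the four-punctured sphere and let $G$ be simply connected of type $F_4$, $E_6$ or $E_7$. There is a family of quadruples $\mathbf C$, described in the table, with the following property. For a Zariski dense set of parameters, $M(\mathbf C)$ has a component that contains a Zariski dense representation and whose normalization is a Fricke cubic.*

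| $G$ | $\mathcal C_1=\mathcal C_2$ | $\mathcal C_3$ | $\mathcal C_4$ | parameters |
|---|---|---|---|---|
| $F_4$ | $B_4$ (16) | $C_3A_1$ (28) | $\tilde A_1T_3$ (46) | 3 |
| $E_6$ | root elements (22) | $A_2A_2A_1T_1$ (58) | $A_3A_1A_1T_1$ (56) | 2 |
| $E_7$ | root elements (34) | $A_5A_1T_1$ (94) | $A_3A_2A_1T_1$ (106) | 2 |

Semisimple classes are labelled by their centralizers. The dimension of each class is in brackets.

### Scope

Theorem A needs some hypothesis, because Boalch's expectation fails if read literally. For $\mathrm{GL}_3$ and a sphere with three generic punctures, the character variety is a smooth projective cubic surface minus a nodal plane cubic [EOR]. Its Euler characteristic is $8$, whereas a smooth Fricke cubic has Euler characteristic $6$. Add a fourth puncture with scalar monodromy and apply middle convolution. By [Ya, §5] this gives an isomorphic $\mathrm{GL}_6$ character variety with four noncentral classes, of eigenvalue multiplicities $(4,1,1)$, $(4,1,1)$, $(4,1,1)$, $(3,3)$.

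I do not classify the components with no active curve, or decide whether the torus occurs in genus zero. The method does not compute the coefficients in (1), and I have no analogue of Theorem B for $E_8$.

The proof of Theorem A has three steps. Goldman's twist flow along an active curve gives a $\mathbb C^*$-fibration of $X$ (§3). A positivity property of Dehn twists forces a second such fibration (§4). Two such fibrations determine the boundary of $X$ (§5).

## 2. The Poisson structure

Fix a maximal torus $T$ with Weyl group $W$, so that $G/\!/G=T/W$. Fix a nondegenerate invariant symmetric form $\langle\,,\rangle$ on $\mathfrak g$ that is rational and positive definite on the cocharacter lattice $X_*(T)$. The trace form of a faithful representation is an example. Let $\mathrm{Mod}(\Sigma)$ be the orientation-preserving mapping class group, which may permute the punctures.

We use two standard facts [Go, GHJW, AKM, LS].

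**(F1)** The normal space to the orbit of $\rho\in R$ is $H^1=H^1(\Sigma,\mathfrak g_\rho)$. Poincaré duality gives a skew map
$$\beta:(H^1)^*\cong H^1_c\to H^1 .$$
Its image $H^1_{\rm par}$ consists of the classes that vanish around the punctures. The formula $\{\phi,\psi\}(\rho)=d\psi(\beta\,d\phi)$ defines a $\mathrm{Mod}(\Sigma)$-invariant Poisson bracket on $\mathcal O(M)$. The subvariety $M(\mathbf C)$ and its irreducible components are Poisson.

**(F2)** Let $\gamma$ be a simple closed curve and let $g$ commute with $\rho(\gamma)$. Cutting the local system along $\gamma$ and regluing by $g$ gives a representation $\rho^g$. For $\chi\in\mathcal O(G)^G$ put $\chi_\gamma(\rho)=\chi(\rho(\gamma))$, and define the gradient by
$$\langle\nabla\chi(g),Y\rangle=\tfrac{d}{dz}\big|_{z=0}\,\chi(ge^{zY}).$$
Then the Hamiltonian vector field $\{\chi_\gamma,\cdot\}$ has the complete flow
$$[\rho]\mapsto[\rho^{\exp(z\nabla\chi(\rho(\gamma)))}].$$
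Also $\tau_\gamma[\rho]=[\rho^{\rho(\gamma)}]$. The sign conventions needed here depend only on the orientation of $\Sigma$, and not on $\gamma$.

The bracket on $\mathcal O(X_0)$ extends to $\mathcal O(X)$ [Kal]. The flows in (F2) remain complete on $X$, because $X\to X_0$ is finite.

**Lemma 1.** *There is a nowhere vanishing regular $2$-form $\omega$ on $X_{\rm reg}$ with $d\phi\wedge d\psi=\{\phi,\psi\}\,\omega$.*

*Proof.* On $X_{\rm reg}$ the Poisson bivector is a section of a line bundle. So it suffices to show that the bracket does not vanish identically along any irreducible curve $Y\subset X_0$.

Choose $\phi\in\mathcal O(M)$ nonconstant on $Y$. The representations with closed orbit form a constructible set that maps onto $M$. Each $\overline{\mathcal C_i}$ is a finite union of classes. Hence there is a smooth irreducible locally closed $Y'\subset R$, dominating $Y$, on which orbits are closed and the classes at the punctures are constant.

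Tangent vectors to $Y'$ have classes in $H^1_{\rm par}$. So at a general $\rho\in Y'$ the form $d\phi$ is nonzero on $H^1_{\rm par}$. As $\beta$ is skew, $\beta\,d\phi\neq0$.

The stabilizer of $\rho$ is reductive and fixes $\beta\,d\phi$. Thus some invariant linear form on $H^1$ is nonzero on $\beta\,d\phi$. Since $\pi_1\Sigma$ is free, $R$ is smooth. By Luna's slice theorem [Lu], every invariant linear form on $H^1$ is therefore $d\psi$ for some $\psi\in\mathcal O(M)$. For this $\psi$ we have $\{\phi,\psi\}(\rho)\neq0$. ∎

## 3. The fibration defined by an active curve

**Lemma 2.** *Let $h\in T$ and $L=Z_G(h)$. Let $\xi\in\mathfrak t$ be fixed by $L$, and let $a\in\mathbb C$. There is $\chi\in\mathcal O(G)^G$ with*
$$\nabla\chi(he^N)=\xi+aN\quad\text{for every nilpotent }N\in\mathfrak l .$$

*Proof.* The map $Y\mapsto he^Y$ identifies the analytic germs $(\mathfrak l/\!/L,0)$ and $(G/\!/G,[h])$. Both are the germ of $\mathfrak t/W_h$ at $0$.

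So the $L$-invariant polynomial $\langle\xi,Y\rangle+\frac a2\langle Y,Y\rangle$ defines a holomorphic germ at $[h]$. Choose a regular $\chi$ that agrees with this germ modulo the square of the maximal ideal. The two then have the same differential at every point of $G$ above $[h]$.

The vector $\nabla\chi(he^N)$ is fixed by the centralizer of $he^N$. Hence it lies in $\mathfrak l$ and commutes with $N$. The differential of $\exp$ at $N$ is the identity modulo $[N,\mathfrak l]$. It follows that $\langle\nabla\chi(he^N),Y\rangle=\langle\xi+aN,Y\rangle$ for all $Y\in\mathfrak l$. ∎

Call a dominant morphism $f:X\to B$ to a smooth affine curve a *twist fibration* if there is a finite extension $F'$ of $\mathbb C(B)$ with the following two properties. First, over $F'$ the generic fibre becomes $\operatorname{Spec}F'[t^{\pm1}]$. Second,
$$\omega=\frac1\kappa\,\frac{ds}{s}\wedge\frac{dt}{t}, \tag{2}$$
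where $\kappa\in\mathbb Q_{>0}$, and $s\in F'$ is such that $s$ and $s^{-1}$ are integral over $\mathcal O(B)$.

Let $F_\gamma$ be the algebraic closure in $\mathbb C(X)$ of the field generated by all the $\chi_\gamma$.

**Proposition 3.** *If $\gamma$ is not active, a positive power of $\tau_\gamma$ fixes $X_0$ pointwise.*

*If $\gamma$ is active, there is a twist fibration $f:X\to B$ with $\mathbb C(B)=F_\gamma$. Moreover, some positive power $\tau_\gamma^k$ preserves $X_0$ and each fibre of $f$, and acts in the coordinates (2) by*
$$t\mapsto a\,s^m\,t,\qquad a\in\mathbb C^*,\quad m\in\mathbb Z_{>0}. \tag{3}$$

*Proof.* By (F2) the functions $\chi_\gamma$ Poisson commute. By Lemma 1 the closure $\bar C$ of the image of $X\to T/W$, $[\rho]\mapsto[\rho(\gamma)]$, is therefore a point or a curve.

Let $C\subset T$ be an irreducible component of the preimage of $\bar C$. Let $A$ be the algebraic subgroup generated by $C$, with Lie algebra $\mathfrak a$, and put $k=|A/A^\circ|$.

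Take a general $h\in C$. The group $Z_G(h)$ is generated by $T$, the root groups with $\alpha(h)=1$, and lifts of the $w\in W$ with $w(h)=h$. As $h$ is general, each of these equations holds on all of $C$. So $Z_G(h)$ centralizes $A$, and Lemma 2 applies to every $\xi\in\mathfrak a$.

Every point of $X_0$ above $[h]$ is represented by some $\rho$ with Jordan decomposition $\rho(\gamma)=he^N$. Write $h^k=e^\xi$ with $\xi\in\mathfrak a$. Then $\tau_\gamma^k$ reglues by $\exp(\xi+kN)$. By Lemma 2 and (F2), above $[h]$ it is the time-one flow of some $\chi_\gamma$. If $\gamma$ is not active, this function is constant on $X_0$ and its flow is trivial. This proves the first claim.

Now let $\gamma$ be active. Let $B$ be the normalization of $\bar C$ in $F_\gamma$, and let $f:X\to B$ be the induced map. A general fibre $E$, lying above $[h]$, is a smooth irreducible affine curve in $X_{\rm reg}$.

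A local coordinate $\zeta$ on $C$ at $h$ is also a local coordinate on $B$. Put $\delta=h^{-1}dh/d\zeta\in\mathfrak a\setminus\{0\}$. The vector field $v=\{\zeta,\cdot\}$ is tangent to $E$ and has no zeros on it.

For $\chi$ as in Lemma 2, taking $N=0$ gives $d(\chi|_C)/d\zeta=\langle\xi,\delta\rangle$ at $h$. So $\{\chi_\gamma,\cdot\}=\langle\xi,\delta\rangle v$ along $E$. Thus, for $\xi\in\mathfrak a$ and $a'\in\mathbb C$,
$$\text{regluing by }\exp(\xi+a'N)\text{ acts on }E\text{ as the flow of }v\text{ for time }\langle\xi,\delta\rangle. \tag{4}$$

The form is positive definite on $X_*(A)$, hence nondegenerate on $\mathfrak a$. So $\langle\mathfrak a,\delta\rangle\ne0$, and $v$ is complete. Therefore $E\cong\mathbb C/\Lambda$, where $\Lambda$ is the discrete group of periods of $v$. By (4),
$$0\neq 2\pi i\,\langle X_*(A),\delta\rangle\subset\Lambda. \tag{5}$$
Since $E$ is not compact, $\Lambda\cong\mathbb Z$ and $E\cong\mathbb C^*$.

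By (5) and the rationality of the form, $\delta$ is a complex multiple of a cocharacter. There are only countably many such directions, so the direction of $\delta$ is constant along $C$. Hence
$$C=\{h_0\lambda(s):s\in\mathbb C^*\}$$
for a primitive $\lambda\in X_*(A)$.

Choose a finite extension $F'$ of $F_\gamma$ that contains $s$ and over which the two punctures of the generic fibre are rational. The generic fibre then becomes $\operatorname{Spec}F'[t^{\pm1}]$. The functions $s^{\pm1}$ are integral over $\mathcal O(B)$ because $C\to\bar C$ is finite.

Take $\zeta=\log s$, so that $\delta=\lambda$. Being complete on $\mathbb C^*$, the field $v$ equals $\kappa\,t\partial_t$ for some nonzero $\kappa\in F'$. By (5), $\kappa\langle\lambda,\lambda\rangle$ takes integer values, so $\kappa$ is a rational constant. Replacing $t$ by $t^{-1}$ if necessary, we get $\kappa>0$. This proves (2).

Finally write $h_0^k=e^{\xi_0}$ with $\xi_0\in\mathfrak a$. By (4), $\tau^k_\gamma$ is the flow of $v$ for time $\langle\xi_0,\lambda\rangle+k\langle\lambda,\lambda\rangle\log s$. This gives (3), with $m=k\kappa\langle\lambda,\lambda\rangle>0$. ∎

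## 4. A second fibration

**Proposition 4.** *If $\gamma$ is active, there is an active curve $\gamma'$ with $F_{\gamma'}\neq F_\gamma$.*

*Proof.* Suppose that all active curves give the same field $F$. The stabilizer $\Gamma$ of $X_0$ has finite index in $\mathrm{Mod}(\Sigma)$. It preserves $\omega$ and permutes the active curves, so it preserves $F$. We will construct a homomorphism from a finite index subgroup to $\mathbb Z$ that is positive on active twists.

The generic fibre of $X$ over $F$ has either one place at infinity of degree two, or two of degree one. Choose such a place, with residue field $\tilde F$, and replace $\Gamma$ by its stabilizer. Then $\Gamma$ acts on
$$\mathbb C(X)\otimes_F\tilde F=\tilde F(t),$$
and it fixes each of the two places at infinity, $t=0$ and $t=\infty$. Hence every $\phi\in\Gamma$ satisfies $\phi^*t=u_\phi t$ for some $u_\phi\in\tilde F^*$.

By (2), $\omega=\eta\wedge dt/t$ for a rational $1$-form $\eta$ on the smooth projective curve with function field $\tilde F$. This form is $\Gamma$-invariant. On a finite cover it becomes $\pm\kappa^{-1}ds/s$, with $s$ nonconstant. So $\eta$ has a pole $p$ with positive residue.

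As $\eta$ has finitely many poles, we may replace $\Gamma$ by the finite index subgroup fixing $p$. Then
$$\nu(\phi)=\operatorname{ord}_p u_\phi$$
is a homomorphism $\Gamma\to\mathbb Z$.

Let $\gamma'$ be any active curve. Formulas (2) and (3) keep their form under $(s,t)\mapsto(s^{-1},t^{-1})$, and under multiplication of $t$ by an element of $F'^*$. So for $\gamma'$ we may use the present coordinate $t$. Then $\eta$ pulls back to $\kappa^{-1}ds/s$ with $\kappa>0$, so $s$ vanishes above $p$. By (3), $\nu$ is positive on every positive power of $\tau_{\gamma'}$ that lies in $\Gamma$. If $\gamma'$ is not active, $\nu$ vanishes on such powers by Proposition 3.

Now consider the transfer of $\nu$, a homomorphism $V:\mathrm{Mod}(\Sigma)\to\mathbb Z$. It satisfies
$$V(\tau_\gamma)=\sum_i\nu\big(\phi_i^{-1}\tau_\gamma^{\,n_i}\phi_i\big),$$
where the cosets $\phi_i\Gamma$ represent the orbits of $\langle\tau_\gamma\rangle$ on $\mathrm{Mod}(\Sigma)/\Gamma$, and the $n_i$ are the orbit lengths. Each term is the value of $\nu$ on a positive power of a Dehn twist, so it is nonnegative. The term for the trivial coset is positive. Thus $V\ne0$.

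But $\mathrm{Mod}(\Sigma)$ has finite abelianization. In positive genus this already holds for the pure mapping class group [Ko, §5]. In genus zero, $\mathrm{Mod}(\Sigma)$ is a quotient of the sphere braid group, which has finite abelianization. This is a contradiction. ∎

## 5. Surfaces with two twist fibrations

**Proposition 5.** *Let $X$ be a normal affine surface with a nowhere vanishing regular $2$-form $\omega$ on $X_{\rm reg}$. Let $f_i:X\to B_i$, for $i=1,2$, be twist fibrations such that $(f_1,f_2)$ is dominant. Then $X$ is $(\mathbb C^*)^2$ or a Fricke cubic, and $\omega$ is a constant multiple of the form dual to the standard bracket. In the Fricke case one can arrange that $\mathbb C(B_1)=\mathbb C(x)$.*

*Proof.* **Step 1: an anticanonical model.** The form $\frac{ds}s\wedge\frac{dt}t$ has at most a simple pole along every divisor of every normal model of $F'(t)$. In a finite extension, the quantity $1+\operatorname{ord}\omega$ is multiplied by the ramification index. So $\omega$ has at most simple poles on every smooth model of $\mathbb C(X)$.

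Consider the smooth projective models $Y$ of $\mathbb C(X)$ on which every prime divisor of $X$ appears, and on which each $f_i$ is a morphism to the smooth completion $\bar B_i$. Choose one with minimal Picard number.

A general fibre $\Phi_i$ of $f_i$ is $\mathbb P^1$, and it dominates the other base. Hence $\bar B_i\cong\mathbb P^1$ and $Y$ is rational.

Write $\operatorname{div}\omega=Z-P$, with $Z$ and $P$ effective and without common components. The divisor $P$ is reduced. Let $\mathcal E$ be the finite set of curves on $Y$ that are neither curves of $X$ nor components of $P$. Then $Z$ is supported on $\mathcal E$.

Let $H$ be a curve of $Y$ that is horizontal for $f_i$ and is not a curve of $X$. It lies under the place $t=0$ or $t=\infty$. By (2), $H\subset P$, and the residue of $\omega$ along $H$ pulls back to $\pm\kappa^{-1}ds/s$. Since $s^{\pm1}$ are integral over $\mathcal O(B_i)$,
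$$\operatorname{Res}_H\omega\text{ has poles, and they all lie above }\bar B_i\setminus B_i. \tag{6}$$

In particular, each $E\in\mathcal E$ is vertical for both fibrations. So it is orthogonal to $\Phi_1+\Phi_2$, which has positive square. By the Hodge index theorem, every nonzero effective divisor supported on $\mathcal E$ has negative square.

By minimality, no $E\in\mathcal E$ is a $(-1)$-curve. Hence $K_Y\cdot E\geq0$, and
$$Z\cdot E=K_Y\cdot E+P\cdot E\ge0 .$$
So $Z^2\ge0$, which forces $Z=0$. The same equation now gives $P\cdot E=0$. Thus $\operatorname{div}\omega=-P$, and the curves in $\mathcal E$ are disjoint from $P$.

Put $U=Y\setminus P$. We claim that
$$\mathcal O(U)=\mathcal O(X). \tag{7}$$
The inclusion $\subset$ follows from normality of $X$. Conversely, let $0\ne\phi\in\mathcal O(X)$, and let $Z'$ be the part of its polar divisor supported on $\mathcal E$. Then $0=\operatorname{div}\phi\cdot Z'\ge-Z'^2$, so $Z'=0$.

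**Step 2: the boundary is a cycle.** The curve $P$ has only nodes as singularities. Otherwise at most two blow-ups would produce a point of multiplicity at least three on the polar divisor, and one more would produce a multiple pole.

The curve $P$ is connected, since $H^1(Y,\mathcal O(-P))=H^1(Y,K_Y)=0$. Its dualizing sheaf is trivial by adjunction, and it is singular by (6). So $P$ is a cycle of rational curves. After blowing up nodes we may write
$$P=D_0+\dots+D_{d-1},\qquad d\geq3,$$
with indices taken modulo $d$. The residue of $\omega$ along each $D_j$ has a pole at both nodes of $P$ on $D_j$.

Let $f:Y\to\bar B$ be either fibration, with general fibre $\Phi$. Adjunction gives $P\cdot\Phi=2$. A fibre above $\bar B\setminus B$ is connected, meets $P$, and contains no curve of $X$. Since $\mathcal E$ is disjoint from $P$, such a fibre is contained in $P$.

By (6), both nodes on a horizontal component lie in such fibres. Each of these fibres is a chain in the cycle, and the component following the chain is again horizontal. As $P\cdot\Phi=2$, there are two possibilities.

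* *Type I.* $P$ consists of one bisection and the support of one fibre.
* *Type II.* $P$ consists of two sections and the supports of two fibres.

**Step 3: type II gives the torus.** Suppose that one fibration, say $f_1$, has type II. Choose a coordinate $u_1$ on $\bar B_1$ with its zero and pole at the two boundary fibres.

On $\Phi_2$ the function $u_1$ is nonconstant, so it has a zero at one point of $\Phi_2\cap P$ and a pole at the other. Therefore $f_2$ also has type II, and its two boundary sections lie in $u_1^{-1}\{0,\infty\}$. Define $u_2$ in the same way as $u_1$. Then
$$P=u_1^{-1}\{0,\infty\}\cup u_2^{-1}\{0,\infty\},$$
so $(u_1,u_2):U\to(\mathbb C^*)^2$ is proper.

The form $\frac{du_1}{u_1}\wedge\frac{du_2}{u_2}$ is a nonzero section of $K_Y+P\sim0$. It is thus a constant multiple of $\omega$, and the map is étale. A connected finite étale cover of a torus is a torus. By (7), $X=U\cong(\mathbb C^*)^2$, and $\omega$ is translation invariant.

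**Step 4: type I gives a triangle.** Now let both fibrations have type I. We use the developing map of the boundary, as in [GHK].

Number the cycle so that $D_0$ is the bisection of $f_1$. The curve $\Phi_2$ meets the boundary fibre of $f_1$. So the bisection of $f_2$ is $D_l$ for some $0<l<d$.

Define $v_i\in\mathbb Z^2$ for all $i\in\mathbb Z$ by
$$v_0=(1,0),\qquad v_1=(0,1),\qquad v_{i-1}+v_{i+1}=-D_i^2\,v_i .$$
Then $\det(v_i,v_{i+1})=1$. By periodicity of the recurrence, there is $\mu\in\mathrm{SL}_2(\mathbb Z)$ with $\mu v_i=v_{i+d}$ for all $i$.

Let $j\in\{0,l\}$. Write the boundary fibre of the corresponding fibration as $\sum_{j<i<j+d}m_iD_i$, and put $m_j=m_{j+d}=0$. This fibre has intersection number $2$ with $D_j$, so $m_{j+1}=m_{j+d-1}=1$. It is orthogonal to its own components, so the $m_i$ satisfy the same recurrence as the $v_i$. Therefore
$$m_i=\det(v_j,v_i)\qquad(j\le i\le j+d).$$
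So $v_{j+1},\dots,v_{j+d-1}$ lie in an open half-plane bounded by $\mathbb Rv_j$, and $v_{j+d}=\pm v_j$. The equations $\det(v_j,v_{j+d-1})=1=\det(v_{j+d-1},v_{j+d})$ show that the sign is minus.

Thus $\mu$ negates the independent vectors $v_0$ and $v_l$, and so $\mu=-1$. It follows that $v_0,\dots,v_{2d-1}$ span the rays of a complete smooth fan, symmetric under $-1$.

Blowing up $D_i\cap D_{i+1}$ inserts the vectors $\pm(v_i+v_{i+1})$. Conversely, a vector that is the sum of its neighbours corresponds to a $(-1)$-curve, and contracting that curve deletes the vector and its negative. In dimension two, every primitive vector appears after finitely many insertions, and every smooth refinement of a smooth fan arises by insertions.

So we may blow up until $(-1,1)$ appears, and then contract until only $\pm(1,0),\pm(0,1),\pm(-1,1)$ remain. This preserves $U$, the curve $D_0$, and the equation $\operatorname{div}\omega=-P$. Now $P$ is a triangle of $(-1)$-curves.

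**Step 5: the equation.** The divisor $-K_Y=P$ is nef and has square $3$. So $Y$ is a weak del Pezzo surface of degree three. Its anticanonical map is a birational morphism onto a normal cubic surface $S\subset\mathbb P^3$, and it contracts exactly the curves orthogonal to $P$ [Do, §8.3].

These curves are disjoint from $P$. Hence $P$ is a plane section of $S$ that forms a triangle of lines in the smooth locus. By (7), $X\cong S\setminus P$.

In suitable affine coordinates, $X$ has equation $xyz+q(x,y,z)=0$ with $\deg q\le2$, and $D_0$ is the line at infinity of the plane $x=0$. Smoothness at the vertices of the triangle says that $x^2,y^2,z^2$ all occur in $q$. Translations remove the terms $xy,yz,zx$, and rescaling gives (1).

The form $dx\wedge dy/(xy+2z+b_3)$ has divisor $-P$ on $S$, so it is a constant multiple of $\omega$.

Finally, $x$ is regular on $X$ and has no pole along $D_0$. So it has no pole on the complete generic fibre of $f_1$, and $x\in\mathbb C(B_1)$. The general fibre of $x$ is an irreducible conic. Hence $\mathbb C(B_1)=\mathbb C(x)$. ∎

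## 6. Proof of Theorem A

Let $\gamma'$ be as in Proposition 4. The fields $F_\gamma$ and $F_{\gamma'}$ are distinct, have transcendence degree one, and are algebraically closed in $\mathbb C(X)$. So together they have transcendence degree two. Propositions 3 and 5 now give parts 1 and 2.

In the Fricke case we have $F_\gamma=\mathbb C(x)$. Since $x:X\to\mathbb C$ is surjective, $\mathbb C(x)\cap\mathcal O(X)=\mathbb C[x]$. So each $\chi_\gamma$ is a polynomial in $x$.

Put $x=r+r^{-1}$. After translating $y$ and $z$ by rational functions of $x$, the generic fibre has equation $t\bar t=g(x)$, where
$$t=y+rz,\qquad \bar t=y+r^{-1}z.$$
The involutions $\iota_y$ and $\iota_z$ send $t$ to $-\bar t$ and $-r^2\bar t$ respectively. So $\iota_y\iota_z$ multiplies $t$ by $r^{\pm2}$.

By (3), $\tau_\gamma^k$ multiplies $t$ by a nonconstant $u\in\mathbb C(r)$ such that $u^{\pm1}$ are integral over $\mathbb C[x]$. Thus $u=ar^e$ with $a\in\mathbb C^*$ and $e\ne0$. By the Galois symmetry $r\mapsto r^{-1}$, it multiplies $\bar t$ by $ar^{-e}$. It preserves $t\bar t$, so $a^2=1$. Hence $\tau_\gamma^{2k}=(\iota_y\iota_z)^{\pm e}$. ∎

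**Corollary 6.** *Let $[\rho]\in X_0$, let $\gamma$ be a simple closed curve, and let $e^N$, with $N$ nilpotent, be the unipotent part of $\rho(\gamma)$. If the map $z\mapsto[\rho^{\exp(zN)}]$ is nonconstant, then $\gamma$ is active and $X$ is a Fricke cubic.*

*Proof.* By Lemma 2 with $\xi=0$ and $a=1$, this map is an integral curve of some $\{\chi_\gamma,\cdot\}$. So it lies in $X_0$, and $\gamma$ is active.

The map is polynomial. It lifts to an integral curve in $X$, which is also polynomial because $X\to X_0$ is finite. There is no nonconstant polynomial map $\mathbb C\to(\mathbb C^*)^2$, so Theorem A gives the result. ∎

## 7. Proof of Theorem B

### 7.1. A deformation argument

Let $G$ be simple. Let $\sigma_1,\sigma_2,\sigma_3\in G$ be commuting involutions with product $1$, and let $\mathfrak k\subset\mathfrak g$ be their common fixed subalgebra. Take $\xi_i\in\mathfrak g^{\sigma_i}$, with $\xi_1=N$ nilpotent and $\xi_2,\xi_3$ semisimple.

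For small $\epsilon\ne0$, let $\mathcal C_3$ and $\mathcal C_4$ be the classes of $\sigma_2e^{\epsilon\xi_2}$ and $\sigma_3e^{\epsilon\xi_3}$. The centralizer of $\sigma_ie^{\epsilon\xi_i}$ in $\mathfrak g$ is then the centralizer of $\xi_i$ in $\mathfrak g^{\sigma_i}$. Let $\mathcal C$ be a further class, and consider the following conditions.

* **(a)** The orthogonal projections of the $\xi_i$ to $\mathfrak k$ sum to zero. No nonzero element of $\mathfrak k$ commutes with all the $\xi_i$.
* **(b)** For each $\epsilon\neq0$ we can write $\sigma_1e^{\epsilon N}=g_1g_2$, with $g_1,g_2\in\mathcal C$ and $\mathrm{Ad}(g_1)N\ne N$. The Zariski closure $H$ of $\langle g_1,g_2\rangle$ does not depend on $\epsilon$.
* **(c)** The only subalgebra of $\mathfrak g$ that contains $\operatorname{Lie}H,\xi_2,\xi_3$ and is stable under $H,\sigma_2,\sigma_3$ is $\mathfrak g$.
* **(d)** $2\dim\mathcal C+\dim\mathcal C_3+\dim\mathcal C_4=2\dim G+2$.

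**Proposition 7.** *Assume (a)–(d). For all small $\epsilon$ outside a countable set, $M(\mathcal C,\mathcal C,\mathcal C_3,\mathcal C_4)$ has a component that contains a Zariski dense representation and whose normalization is a Fricke cubic.*

*Proof.* **Existence of a representation.** Put $k_i=e^{\epsilon y_i}e^{w_i}$, with $y_i\in\mathfrak g$ and $w_i\in\mathfrak g^{\sigma_i}$. The function
$$\Psi=\epsilon^{-1}\log\prod_{i=1}^3k_i\,\sigma_ie^{\epsilon\xi_i}\,k_i^{-1}$$
extends holomorphically to $\epsilon=0$. Its value there is
$$\sum_{i=1}^3\mathrm{Ad}(\sigma_1\cdots\sigma_{i-1})\Big((1-\mathrm{Ad}\,\sigma_i)y_i+e^{\operatorname{ad}w_i}\xi_i\Big).$$
The terms involving the $y_i$ range over $\mathfrak k^\perp$. So by (a) this expression has a zero with all $w_i=0$.

Its differential at that zero is surjective. Indeed, a vector orthogonal to the image lies in $\mathfrak k$ and is orthogonal to each $[\mathfrak g^{\sigma_i},\xi_i]$. It therefore commutes with each $\xi_i$, and is zero by (a).

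The implicit function theorem gives a solution $k_i(\epsilon)$ of $\Psi=0$ with $k_i(0)=1$. After conjugating we may assume $k_1=1$. Take $g_1,g_2$ from (b), and put $g_{i+1}=k_i\sigma_ie^{\epsilon\xi_i}k_i^{-1}$ for $i=2,3$. Then $g_1g_2g_3g_4=1$. Call this representation $\rho$.

**Density.** Outside a countable set of $\epsilon$, the Lie algebra of the Zariski closure of $\langle e^{2\epsilon\xi_i}\rangle$ contains $\xi_i$. We consider only such $\epsilon$.

Suppose $\rho$ fails to be Zariski dense along a sequence $\epsilon\to0$. Along a subsequence, the Lie algebras of the Zariski closures converge in a Grassmannian to a proper subalgebra. This subalgebra contains $\operatorname{Lie}H,\xi_2,\xi_3$ and is stable under $H,\sigma_2,\sigma_3$, contradicting (c). So $\rho$ is Zariski dense for small $\epsilon$.

Similarly, the centralizer of $\langle g_3,g_4\rangle$ is finite for small $\epsilon$. A vector fixed by $g_3$ and $g_4$ is fixed by $\sigma_1e^{\epsilon N}$ and commutes with each $\mathrm{Ad}(k_i)\xi_i$. A limit of such vectors of norm one would contradict (a).

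**The component.** Since $\rho$ is Zariski dense, it is a stable point of $R$, and the product map $\mathcal C\times\mathcal C\times\mathcal C_3\times\mathcal C_4\to G$ is a submersion at $\rho$. By (d), $[\rho]$ lies on a two-dimensional component.

Let $\gamma$ surround the first two punctures. Regluing by $e^{zN}$ conjugates $g_1,g_2$ by $e^{\pm zN}$ and leaves $g_3,g_4$ fixed. Suppose the resulting curve in $M$ were constant. By stability, all these representations would be conjugate to $\rho$, by elements of the finite centralizer of $\langle g_3,g_4\rangle$. Then $e^{zN}g_1e^{-zN}$ would be constant, contrary to (b). So Corollary 6 applies. ∎

It remains to give data satisfying (a)–(d). In each case the classes $(\mathcal C_3,\mathcal C_4)$ will be parametrized by a coset of a torus. We obtain all but countably many small multiples of a general vector in its Lie algebra. The resulting set of parameters is Zariski dense.

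### 7.2. Type $F_4$

Use the roots $\pm e_i\pm e_j$, $\pm e_i$ and $\frac12(\pm e_1\pm e_2\pm e_3\pm e_4)$, and identify $\mathfrak t$ with its dual by making the $e_i$ orthonormal. Put
$$\sigma_1=e^{2\pi i e_1},\qquad\sigma_2=e^{\pi i(e_1-e_2)},\qquad\sigma_3=e^{\pi i(e_1+e_2)} .$$
The centralizer of $\sigma_1$ is $\mathrm{Spin}_9$. We have $\mathfrak g=\mathfrak{so}_9\oplus S_+\oplus S_-$, where $S_\pm$ are the half-spin modules of the long root subalgebra $\mathfrak{so}_8$. Let $\mathcal C$ be the class of $\sigma_1$, of dimension $16$.

Put
$$\eta_0=\tfrac12(e_1+e_2),\quad\eta_1=\tfrac12(e_1-e_2),\quad\eta_2=\tfrac12(e_3+e_4),\quad\eta_3=\tfrac12(e_3-e_4).$$
Then $\mathfrak g^{\sigma_3}=\mathfrak{sl}_2\oplus\mathfrak{sp}_6$. Its roots are $\pm2\eta_0$, together with $\pm2\eta_i$ and $\pm\eta_i\pm\eta_j$ for distinct $i,j\in\{1,2,3\}$. The involution $\sigma_2$ is conjugate to $\sigma_3$.

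Take general $p,q,r\in\mathbb C$ and put $\theta=2pe_1+2qe_3$. Then $(\eta_0,\eta_1,\eta_2,\eta_3)(\theta)=(p,p,q,q)$. We choose the $\xi_i$ as follows.

*The element $\xi_2$.* Put $\xi_2=0$. Then $\dim\mathcal C_3=52-24=28$.

*The element $N$.* The roots $\pm e_1\pm e_3$ define a subalgebra $\mathfrak{so}_4=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ containing $\theta$. Let $N=-\theta+Y_1$, where $Y_1$ is a sum of four root vectors chosen so that both components of $N$ are nilpotent. As $p\ne\pm q$, all four root vectors are nonzero, and $N$ is regular nilpotent in $\mathfrak{so}_4$.

*The element $\xi_3$.* Put $\xi_3=\theta+Y_3$, where $Y_3$ is a sum of root vectors for $\pm\eta_1\pm\eta_2$. Choose it so that the component of $\xi_3$ in the corresponding $\mathfrak{sp}_4$ is
$$\begin{pmatrix}p&1&0&1\\ A&q&1&0\\0&B&-p&-A\\B&0&-1&-q\end{pmatrix}.$$
The characteristic polynomial of this matrix is
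$$\lambda^4-(p^2+q^2+2A+2B)\lambda^2+(pq+A+B)^2-4pqA.$$
With $\Delta=(r^2-p^2)/2$, take
$$A=\frac{\Delta(\Delta+2pq-2q^2)}{4pq},\qquad B=\Delta-A .$$
Then $A,B\neq0$, and the eigenvalues are $\pm r,\pm q$. So $\xi_3$ is conjugate in $\mathfrak g^{\sigma_3}$ to the element of $\mathfrak t$ with $\eta$-coordinates $(p,r,q,q)$. Its centralizer in $\mathfrak g^{\sigma_3}$ has only the roots $\pm(\eta_2-\eta_3)$. Thus $\dim\mathcal C_4=46$.

**Condition (d).** We have $16+16+28+46=2\cdot52+2$.

**Condition (a).** The projections of $\xi_1,\xi_2,\xi_3$ to $\mathfrak k$ are $-\theta,0,\theta$.

Let $\mathfrak b$ be a subalgebra that contains $N$ and $\xi_3$ and is stable under the $\sigma_i$. It contains $\theta$, $Y_1$ and $Y_3$. The operator $\operatorname{ad}\theta$ has distinct eigenvalues on the four summands of $Y_1$, and likewise on those of $Y_3$. So $\mathfrak b$ contains all eight root vectors.

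Taking brackets gives the roots $\pm2\eta_1=\pm(e_1-e_2)$ and $\pm2\eta_2=\pm(e_3+e_4)$. Together with $\pm e_1\pm e_3$, these generate all the long roots. The root $\eta_1+\eta_2$ belongs to a half-spin module, which we label $S_+$. Hence
$$\mathfrak b\supset\mathfrak{so}_8\oplus S_+. \tag{8}$$

Apply this to the centralizer of an element of $\mathfrak k$ that commutes with the $\xi_i$. That element centralizes $\mathfrak{so}_8$, which is semisimple of maximal rank. So it is zero.

**Condition (b).** The element $N\in\mathfrak{so}_4\subset\mathfrak{so}_9$ has the form $u\wedge v$. Here $u,v\in\mathbb C^4$ are orthogonal, $u$ is isotropic, and $v$ is not. Let $j\in\mathrm{Spin}_9$ lift the negative of the reflection in $v$. Then $\mathrm{Ad}(j)N=-N$.

The two lifts $j$ and $j\sigma_1$ are conjugate to $\exp\pi i(e_1+e_2+e_3\pm e_4)$. All short roots are conjugate under $W$, so both lifts lie in $\mathcal C$. Take
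$$g_1=j,\qquad g_2=j\sigma_1e^{\epsilon N}=e^{-\epsilon N/2}\,j\sigma_1\,e^{\epsilon N/2}.$$
Then (b) holds, with $H=\langle j,\sigma_1,e^{\mathbb CN}\rangle$.

**Condition (c).** The element $j$ acts on $\mathbb C^8$ with determinant $-1$. So it normalizes $\mathfrak{so}_8$ and exchanges $S_+$ and $S_-$. By (8), a subalgebra as in (c) contains $S_+\oplus S_-$, which generates $\mathfrak g$.

### 7.3. Types $E_6$ and $E_7$

Take the subgroup $\mathrm{SL}_3\subset G$ of an $A_2$ root subsystem. There is a standard decomposition
$$\mathfrak g=\mathfrak{sl}_3\oplus\mathfrak l\oplus(\mathbb C^3\otimes J)\oplus(\mathbb C^3\otimes J)^* .$$
For $E_6$ we have $(\mathfrak l,J)=(\mathfrak{sl}_3\oplus\mathfrak{sl}_3,\ \mathbb C^3\otimes\mathbb C^3)$. For $E_7$ we have $(\mathfrak l,J)=(\mathfrak{sl}_6,\ \Lambda^2\mathbb C^6)$. Write $\mathbb C^3\otimes J=J_1\oplus J_2\oplus J_3$.

Let $\sigma_i\in\mathrm{SL}_3$ be diagonal, with entry $1$ in position $i$ and $-1$ elsewhere. It is the central element of the subgroup $S_i\cong\mathrm{SL}_2$ acting on the other two coordinates. The algebra $\mathfrak k$ is the sum of $\mathfrak l$ and the diagonal of $\mathfrak{sl}_3$. Moreover,
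$$\mathfrak g^{\sigma_i}=\operatorname{Lie}S_i\oplus\mathfrak h_i,\qquad\mathfrak h_i=J_i^*\oplus(\mathfrak l\oplus\mathbb C)\oplus J_i .$$
The graded algebra $\mathfrak h_i$ is $\mathfrak{sl}_6$ for $E_6$ and $\mathfrak{so}_{12}$ for $E_7$.

We use the Tits–Kantor–Koecher model of $\mathfrak h_i$. Write $V_m=\operatorname{Sym}^m\mathbb C^2$.

* For $E_6$, put $Q=V_2$, $\mathfrak d=\mathfrak{sl}(Q)$ and $J=\operatorname{End}Q$.
* For $E_7$, put $Q=V_3\oplus V_1$, with an $\mathrm{SL}_2$-invariant symplectic form. Put $\mathfrak d=\mathfrak{sp}(Q)$, and let $J$ be the space of self-adjoint operators on $Q$.

In both cases $J$ is a Jordan algebra under $a\circ b=\frac12(ab+ba)$. Let $\mathsf e,\mathsf h,\mathsf f$ be the standard basis of $\mathfrak{sl}_2$. The model is
$$\mathfrak h=(1\otimes\mathfrak d)\oplus(\mathfrak{sl}_2\otimes J)\subset\mathfrak{gl}(\mathbb C^2\otimes Q),$$
graded by $\mathsf h\otimes1$.

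Fix a graded isomorphism $\varphi_2:\mathfrak h\to\mathfrak h_2$. It sends $\mathsf h\otimes a$ into $\mathfrak l$ whenever $a$ is traceless. Let $w\in S_1$ represent the nontrivial Weyl element, and put $\varphi_3=\mathrm{Ad}(w)\varphi_2:\mathfrak h\to\mathfrak h_3$. Note that $w$ centralizes $\mathfrak l$.

As an $\mathrm{SL}_2$-module,
$$J=V_0\oplus V_2\oplus V_4\quad(E_6),\qquad J=(V_0\oplus V_4)\oplus V_0\oplus(V_2\oplus V_4)\quad(E_7).$$
For $E_7$ the three groups of terms are the $V_3$ block, the $V_1$ block and the off-diagonal block. In both cases let $V\subset J$ be the unique copy of $V_2$. Its elements are traceless.

**Lemma 8.** *$V$ generates $J$ as a Jordan algebra with unit.*

*Proof.* The generated subalgebra $J'$ is an $\mathrm{SL}_2$-submodule. Let $a\in V$ be a highest weight vector. For $E_6$, the element $a^2$ is nonzero of weight $4$, so $J'=J$.

For $E_7$, view $V_m$ as binary forms in $\mathsf x,\mathsf y$. The block $V_1\to V_3$ of $a$ is multiplication by $\mathsf x^2$. It is injective, and its adjoint is surjective. So $a^2$ is a nonzero vector of weight $4$ in the $V_3$ block, and $J'$ contains the copy of $V_4$ in that block.

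The weight zero vector of this copy is $b=\operatorname{diag}(1,-1,-1,1;0,0)$. The elements $1$ and $b^2$ span the two copies of $V_0$. Finally, $b\circ a$ is off-diagonal of weight $2$. It sends $\mathsf x\mapsto\frac12\mathsf x^3$ and $\mathsf y\mapsto-\frac12\mathsf x^2\mathsf y$, so it is not in $V$. Thus $J'$ also contains the off-diagonal $V_4$. ∎

Choose a nonzero element
$$\zeta_3=\mathsf h\otimes a_0+\mathsf e\otimes a_1+\mathsf f\otimes a_2\in\mathfrak{sl}_2\otimes V$$
that is invariant under the diagonal action of $\mathrm{SL}_2$. It is unique up to scale, and $a_0,a_1,a_2$ is a basis of $V$. For general $c\in\mathbb C$ put
$$\zeta_2=-\mathsf h\otimes a_0+\mathsf e\otimes1+\mathsf f\otimes(c-a_0^2)=\begin{pmatrix}-a_0&1\\c-a_0^2&a_0\end{pmatrix}.$$
Set $\xi_2=\varphi_2(\zeta_2)$ and $\xi_3=\varphi_3(\zeta_3)$. Let $N$ be a root vector of $S_1$, and let $\mathcal C$ be the class of root elements. The two parameters are $\sqrt c$ and the scale of $\zeta_3$.

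**Condition (d).** We have $\zeta_2^2=c$. So $\zeta_2$ is semisimple, and its centralizer in $\mathfrak h$ is $\mathfrak s(\mathfrak{gl}_3\oplus\mathfrak{gl}_3)$ for $E_6$ and $\mathfrak{gl}_6$ for $E_7$. These have dimensions $17$ and $36$.

For $E_6$ we have $\mathbb C^2\otimes Q=V_3\oplus V_1$. By Schur's lemma the nonzero traceless operator $\zeta_3$ acts by distinct scalars on the two summands. Its centralizer is $\mathfrak s(\mathfrak{gl}_4\oplus\mathfrak{gl}_2)$, of dimension $19$.

For $E_7$ we have $\mathbb C^2\otimes Q=V_4\oplus V_2\oplus V_2\oplus V_0$. So $\zeta_3$ spans the $\mathfrak{so}_2$ that rotates the two copies of $V_2$. It is semisimple, with centralizer $\mathfrak{gl}_3\oplus\mathfrak{so}_6$ of dimension $24$.

Adding $\dim S_i=3$ to each centralizer gives the dimensions in the table. Then
$$22+22+58+56=2\cdot78+2,\qquad 34+34+94+106=2\cdot133+2 .$$

**Condition (b).** In $S_1=\mathrm{SL}_2$, the element $\sigma_1e^{\epsilon N}=-e^{\epsilon N}$ is conjugate to
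$$\begin{pmatrix}1&2\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-2&1\end{pmatrix}.$$
The two factors are root elements and generate a Zariski dense subgroup of $S_1$. They do not commute, so the first does not commute with their product. Thus (b) holds, with $H=S_1$.

**Condition (c).** Let $\mathfrak b$ be a subalgebra as in (c), and put $\mathfrak b'=\varphi_2^{-1}(\mathfrak b\cap\mathfrak h_2)$. Since $w\in H$, the algebra $\mathfrak b'$ contains both $\zeta_2$ and $\zeta_3$. The diagonal torus of $S_1$ induces the grading of $\mathfrak h_2$, so $\mathfrak b'$ contains their graded components.

Applying $\operatorname{ad}(\mathsf h\otimes a_0)$ repeatedly to $\mathsf f\otimes(c-a_0^2)$ gives all of $\mathsf f\otimes(c-a_0^2)\,\mathbb C[a_0]$. As $c-a_0^2$ is invertible, this space contains $\mathsf f\otimes1$. Hence $\mathfrak{sl}_2\otimes1\subset\mathfrak b'$.

It follows that the subspace $\{a\in J:\mathfrak{sl}_2\otimes a\subset\mathfrak b'\}$ contains $1$ and $V$. It is a Jordan subalgebra, because
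$$[\mathsf h\otimes a,\ \mathsf e\otimes b]=2\,\mathsf e\otimes(a\circ b).$$
By Lemma 8 it equals $J$.

So $\mathfrak b$ contains $J_2$ and $J_2^*$. Applying $w$, it contains $J_3$ and $J_3^*$. It then contains $[J_2,J_3]=J_1^*$ and $[J_2^*,J_3^*]=J_1$. These six spaces generate a nonzero ideal of $\mathfrak g$, so $\mathfrak b=\mathfrak g$.

**Condition (a).** The projections of $\xi_1,\xi_2,\xi_3$ to $\mathfrak k$ are $0$, $-\varphi_2(\mathsf h\otimes a_0)$ and $\varphi_2(\mathsf h\otimes a_0)$.

An element of $\mathfrak k$ that commutes with $N$ is fixed by $S_1$. If it also commutes with $\xi_2$ and $\xi_3$, its centralizer is a subalgebra as in (c). It is then central in $\mathfrak g$, hence zero.

This completes the proof of Theorem B. ∎
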